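\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Hy}{\mathbf H^3}
\newcommand{\SL}{SL(2,\C)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\eps}{\epsilon}
\newcommand{\En}{\mathsf H}
\newcommand{\hh}{\mathbf h}

\begin{document}

\title[Scattering poles and Sunada's theorem]{Scattering Poles of Hyperbolic $3$-Manifolds and the Converse of Sunada's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_1$ and $\Gamma_2$ be non-elementary, torsion-free, convex co-compact Kleinian groups of infinite co-volume, and suppose that some element of $\Gamma_1$ has transcendental trace. This excludes only countably many manifolds. We prove that $\Hy/\Gamma_1$ and $\Hy/\Gamma_2$ have the same scattering poles if and only if they arise from Sunada's construction. No relation between their topologies is assumed. In particular the poles determine the limit set, and in every deformation space they determine almost every manifold up to isometry.
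\end{abstract}

\maketitle

\section{Statement of Results}

A convex co-compact hyperbolic $3$-manifold of infinite volume has at most finitely many $L^2$ eigenvalues. The discrete spectral data which replace them are the poles of its scattering operator. In this paper we determine exactly how much of the manifold these poles remember, for all manifolds outside an explicit countable set.

Throughout, $\Gamma$ denotes a torsion-free convex co-compact subgroup of $PSL(2,\C)$ with non-empty regular set $\Omega(\Gamma)$, and $M(\Gamma)=\Hy/\Gamma$. The resolvent $(\Delta-s(2-s))^{-1}$ of $M(\Gamma)$ continues meromorphically to $\C$ \cite{MM}. We call its poles, counted with multiplicity, the \emph{scattering poles}. Off the real axis they are the poles of the scattering operator $S(s)$ (see \cite{GN}).

Perry \cite{Per} and Borthwick--McRae--Taylor \cite{BMT} compared the scattering operators of two groups by means of a given equivariant diffeomorphism of the regular sets. They showed that equal operators give isometric manifolds, and that nearby operators give nearly isometric ones. The paper \cite{BMT} closes by asking whether scattering data determine the Hausdorff dimension of the limit set. The poles are much weaker data than the operator, since they come with no marking and no boundary identification. They do determine that dimension \cite{PP}, but Brooks--Gornet--Perry \cite{BGP} used Sunada's method \cite{Sun} to show that they need not determine the manifold.

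We say that $\Gamma_1,\Gamma_2$ are a \emph{Sunada pair} if the following holds after conjugating $\Gamma_2$ in $\Isom(\Hy)$. Both groups have finite index in a discrete group $\Lambda\subset\Isom(\Hy)$, and every element of $\Lambda$ has as many fixed points in $\Lambda/\Gamma_1$ as in $\Lambda/\Gamma_2$. The group $\Lambda$ may contain torsion and orientation-reversing elements. We prove:

\medskip
\noindent\textbf{Main Theorem:} {\em Suppose $\Gamma_1$ and $\Gamma_2$ are non-elementary, and some element of $\Gamma_1$ has transcendental trace. Then the following are equivalent.
\begin{enumerate}
\item[(a)] $M(\Gamma_1)$ and $M(\Gamma_2)$ have the same scattering poles.
\item[(b)] Their non-real scattering poles agree, with finitely many exceptions.
\item[(c)] Their primitive closed geodesics have the same lengths, with multiplicity.
\item[(d)] $\Gamma_1,\Gamma_2$ are a Sunada pair.
\end{enumerate}
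If the two manifolds merely have the same set of lengths of closed geodesics, then $\Gamma_1$ is commensurable with a conjugate of $\Gamma_2$ in $\Isom(\Hy)$.}
\medskip

A non-elementary group with algebraic traces can be conjugated into $PSL(2,\overline\Q)$. The hypothesis therefore fails for only countably many non-elementary manifolds. For all the others the poles determine the limit set itself, up to a M\"obius or anti-M\"obius map. They also determine the volume of the convex core and the renormalized volume, because a Sunada pair has a common cover of equal degree over both members. We draw two further conclusions. In every quasi-conformal deformation space of non-elementary groups, almost every manifold is determined up to isometry by its poles, among manifolds of all topological types (Corollary \ref{generic}). Also, pairs with the same poles which are not Sunada pairs are isolated (Corollary \ref{isolated}). The hypothesis on traces cannot simply be dropped; see the closing remarks.

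Earlier positive results give finiteness or generic uniqueness. Borthwick--Judge--Perry \cite{BJP} proved that the poles determine a geometrically finite surface of infinite area up to finitely many possibilities. Courtois--Kim \cite{CK} proved finiteness for the length spectra of convex co-compact $3$-manifolds of a given homotopy type, under a topological hypothesis. Wolpert \cite{Wol} proved that a generic closed hyperbolic surface is determined by its spectrum, and Battista--Le Quellec--Souto \cite{BLS} have given versions of his theorem for quasi-Fuchsian groups. Pesce \cite{Pes} proved a converse of Sunada's theorem for generic Riemannian metrics when a common finite cover is given. Here the main difficulty is to produce the common cover.

A transcendental trace lets us deform both groups along an algebraic curve without disturbing any coincidence of traces. We follow this curve to a bifurcation point. In this we are guided by the work of Ji--Xie \cite{JX} on multipliers of rational maps, although the rest of our argument is different. Near the bifurcation point we study the zeros of the trace of a long word, as a function of the parameter. Like a localized eigenvalue of a random Schr\"odinger operator, such a zero belongs to one place in the word, and its successive digits describe the letters at increasing distances from that place. Two words with equal traces have the same zeros. A counting argument then shows that they can be cut into corresponding halves, and linear algebra produces the conjugacy.

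Section 2 contains the counting estimates for Kleinian groups that we need. Section 3 passes from poles to lengths and from lengths to traces. In Section 4 we prove the Main Theorem and its corollaries, and end with some remarks.

\section{Kleinian Group Preliminaries}

Let $o\in\Hy$ be the fixed point of $SU(2)$. For $g\in\SL$ write $|g|=d(o,go)=2\log\|g\|$, and let $\ell(g)$ be the translation length. Call $G\subset\SL$ \emph{admissible} if it is the full preimage of a non-elementary convex co-compact Kleinian group with non-empty regular set. Torsion is allowed. Let $L$ be the limit set of $G$ and $\delta>0$ its dimension, and put $G[k]=\{w\in G:|w|\le k\}$. We use the following standard facts.

\begin{enumerate}
\item[(K1)] Hausdorff measure $\mathcal H^\delta$ is Ahlfors regular on $L$, and $\#G[k]\asymp e^{\delta k}$. Every weak limit, as $k\to\infty$, of $e^{-\delta k}$ times the counting measure on $G[k]o$ is bounded by a multiple of $\mathcal H^\delta|_L$ \cite{Su1}.
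\item[(K2)] There is $R$ such that each segment $[o,wo]$, $w\in G$, lies within $R/2$ of $Go$. Hence every element of $G[Jk]$ is a product of $J$ elements of $G[k+R]$. We take $R$ so large that every loxodromic $h\in G$ has a conjugate in $G[\ell(h)+R]$.
\item[(K3)] Representations of $G$ near the inclusion are faithful and have admissible image \cite{Mar,Su2}.
\item[(K4)] If $L$ is not a circle, its stabilizer in $\Isom(\Hy)$ is discrete and contains the image of $G$ with finite index \cite{Gre}. If $L$ is a circle and $G$ has a transcendental trace, then $G$ is not arithmetic, so its commensurator has these properties \cite{Mg}.
\item[(K5)] $G$ preserves a circle if and only if $\tr^2 g$ is real for all $g\in G$.
\end{enumerate}

\begin{lemma}\label{variety}
Given $G$ and $d$, there are $C,\sigma>0$ such that $\#(Z\cap G[n])\le Ce^{(\delta-\sigma)n}$ for every proper algebraic subset $Z\subset\SL$ whose components have total degree at most $d$.
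\end{lemma}

\begin{proof}
We use induction on $\dim Z$, for all $d$ at once. Dimension zero is trivial, and we may take $Z$ irreducible. Put $X=G[n/2+R]$. By (K2) and Cauchy--Schwarz,
\[
\#(Z\cap G[n])^2\le \#X\sum_{u,u'\in X}\#(X\cap u^{-1}Z\cap u'^{-1}Z).
\]
If $u^{-1}Z\ne u'^{-1}Z$, their intersection has smaller dimension and degree at most $d^2$, so the induction hypothesis applies to it. The stabilizer of $Z$ is a proper algebraic subgroup, and hence meets $G$ in an elementary group. Finite subgroups of $G$ have bounded order, and non-zero translation lengths are bounded below. So for each $u$ only $O(n+1)$ elements $u'\in X$ have $u^{-1}Z=u'^{-1}Z$. Both kinds of terms give an exponential saving over $(\#X)^4\asymp e^{2\delta n}$.
\end{proof}

The next result says that two groups cannot nearly coincide without being commensurable. Its uniformity in $A$ and $B$ is essential.

\begin{proposition}\label{gap}
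Let $G,G'$ be admissible, with limit sets $L,L'$ of dimensions $\delta\ge\delta'$. Suppose $L$ is not a circle, and put $E=\{A\in\SL:AL=L'\}$. There are $C,\sigma>0$ such that, for all $A,B\in\SL$ with $A\notin E$,
\[
\#\{w\in G[n]:AwB\in G'\}\le Ce^{(\delta-\sigma)n}.
\]
\end{proposition}

\begin{proof}
We have $G'EG=E$, and by (K4) the set $E$ is empty or a coset of a discrete group. Fix a small $r_0>0$ such that, for each $A$, at most one $A_0\in E$ satisfies $\|A_0^{-1}A-I\|<r_0$. Let $f(A)$ be this norm if such an $A_0$ exists. Otherwise put $f(A)=r_0+d(Ao,Y)$, where $Y$ is the convex hull of $L'$. Then $f$ is invariant under $G'$ on the left. Call $w\in G$ \emph{slow for $A$} if $f(Aw)\le f(A)$. In that case
\begin{equation}\label{slow}
d(Awo,Y)\le\max\{d(Ao,Y),C\}.
\end{equation}

\emph{Step 1: if $A\notin E$, then $\mathcal H^\delta(L\cap A^{-1}L')=0$.} Suppose not. Then $\delta'=\delta$. Let $\xi$ be a density point of the intersection with respect to $\mathcal H^\delta$ on $L\cup A^{-1}L'$. Choose $w_j\in G$ so that $w_jo$ follows the ray to $\xi$ in bounded steps. The points $Aw_jo$ stay at bounded distance from $Y$, so the $Aw_j$ are precompact modulo $G'$. By Ahlfors regularity, the two sets $L$ and $A^{-1}L'$ lie within $o(r)$ of each other in the disc of radius $r$ about $\xi$. Magnifying by $w_j^{-1}$, we see that for any accumulation point $A_\infty$ the sets $L$ and $A_\infty^{-1}L'$ agree off one point. Being perfect, they agree. Thus $f(Aw_j)\to0$.

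Since the steps are bounded, the point of $E$ near $Aw_j$ is $A_0w_j$ for all large $j$, with $A_0$ fixed. So $g=A_0^{-1}A\ne\pm I$ satisfies $w_j^{-1}gw_j\to I$, and therefore fixes $\xi$. As $E$ is countable, there are only countably many such $\xi$. This is a contradiction.

\emph{Step 2: the number of $w\in G[k]$ which are slow for $A$ is $o(e^{\delta k})$, uniformly in $A\notin E$.} Consider a sequence of pairs $(A,k)$ with $k\to\infty$. After passing to a subsequence and translating by $G'$, there are three cases.

(i) $d(Ao,Y)\to\infty$, and $A^{-1}Y$ converges to a point $\xi$ of the sphere. If $w$ is slow, (\ref{slow}) gives $y\in A^{-1}Y$ with $d(wo,y)\le d(o,y)$. The Gromov product of $wo$ and $y$ at $o$ is then at least $|w|/2$. So the slow orbit points accumulate on the sphere only at $\xi$, and (K1) applies.

(ii) $A\to A_\infty\notin E$. By (\ref{slow}) the slow orbit points accumulate on the sphere only in $L\cap A_\infty^{-1}L'$. Apply (K1) and Step 1. This case also proves uniformity on compact sets disjoint from $E$.

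(iii) $A=A_0g$, with $A_0\in E$ and $0<\theta=\|g-I\|\to0$. Put $Q(\xi)=|\det(v,gv)|$, where $v$ is a unit vector representing $\xi\in\mathbf P^1$. Then $Q$ is $O(\theta)$-Lipschitz, and we may assume that $Q/\theta$ converges to the modulus of a non-zero quadratic form. Let $\xi_w$ be the endpoint of the ray from $o$ through $wo$. The singular value decomposition gives, for every $w\in\SL$,
\begin{equation}\label{adjoint}
\|w^{-1}gw-I\|=e^{|w|}Q(\xi_w)+O(\theta).
\end{equation}
Fix $r>0$ much smaller than $r_0$. If $w$ is slow and $e^{|w|}Q(\xi_w)\le r$, then (\ref{adjoint}) equals $f(Aw)\le\theta$. So $Q(\xi_w)/\theta=O(e^{-|w|})$. These orbit points accumulate on the sphere in at most two points, and (K1) applies.

For each remaining slow $w$, define $\tau\in(0,|w|)$ by $e^\tau Q(\xi_w)=r$. Write $w=pw'$, where $po$ is within $R/2$ of the point of $[o,wo]$ at distance $\tau$ from $o$. By (\ref{adjoint}), $f(Ap)\asymp r$. So $Ap$ lies, modulo $G'$, in a fixed compact set disjoint from $E$. The element $w'$ is slow for $Ap$, and $|w'|\le k-|p|+R$. Moreover $|w'|\to\infty$ uniformly, since $f(Apw')\le\theta$. By (ii), each $p$ has $o(e^{\delta(k-|p|)})$ continuations $w'$.

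It remains to bound $\sum_pe^{-\delta|p|}$. Assign to each $p$ one of the corresponding discs with centre $\xi_w$ and radius $Ce^{-\tau}$. For a suitable constant $C$ it meets $L$ in measure $\asymp e^{-\delta|p|}$. If two such discs meet, then $r|e^{-\tau}-e^{-\tau'}|=O(\theta)(e^{-\tau}+e^{-\tau'})$. Hence $|\tau-\tau'|\le1$ and $d(po,p'o)$ is bounded. The discs thus have bounded overlap, and the sum is bounded.

\emph{Step 3.} Put $J=\lceil n/k\rceil$. Write each $w$ to be counted as $w_1\cdots w_J$ with $w_j\in G[k+R]$, and put $A_j=Aw_1\cdots w_j\notin E$. Since $G'A_J=G'B^{-1}$, the coset $G'A_j$ is determined by $w_1,\dots,w_j$ and also by $w_{j+1},\dots,w_J$. For each $j$, either $w_j$ is slow for $A_{j-1}$ or $w_j^{-1}$ is slow for $A_j$. One alternative holds at least $J/2$ times. Count the factors from the left in the first case and from the right in the second. The total is at most
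\[
2\cdot2^J(Ce^{\delta k})^J\kappa^{J/2},
\]
where $\kappa\to0$ as $k\to\infty$ by Step 2. Now fix $k$ with $2C\kappa^{1/2}<1$.
\end{proof}

\section{Scattering Poles, Lengths and Traces}

For loxodromic $\gamma$ let $\lambda_\gamma$ be the eigenvalue of modulus greater than one, so that $e^{\ell(\gamma)}=|\lambda_\gamma|^2$. For $\gamma\in\Gamma$ let $\ell_0(\gamma)$ be the length of the underlying primitive geodesic. Summing over conjugacy classes of $\Gamma$, define
\[
\Theta_\Gamma(l)=\sum_{[\gamma]:\,\ell(\gamma)=l}\frac{\ell_0(\gamma)}{|1-\lambda_\gamma^{-2}|^2},\qquad l>0.
\]
The only scattering theory we need is the following trace formula.

\begin{theorem}[Patterson--Perry \cite{PP}, Guillarmou--Naud {\cite[Theorem 1.1]{GN}}]\label{poisson}
There are $O(r^3)$ scattering poles $\zeta$ with $|\zeta|\le r$, and the distribution
\[
\sum_\zeta e^{(\zeta-1)t}-\sum_l\Theta_\Gamma(l)e^{-l}\,\delta_0(t-l)
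\]
is a smooth function on $t>0$. Here $\delta_0$ is the Dirac mass.
\end{theorem}

The real poles, and any finite set of poles, contribute a smooth function. So condition (b) of the Main Theorem implies $\Theta_{\Gamma_1}=\Theta_{\Gamma_2}$. In particular the two length sets agree.

The length of an element does not determine its trace in general. It does so for elements which are generic in the Galois-theoretic sense of Prasad--Rapinchuk \cite{PR}, and the next lemma adapts their idea. From now on a \emph{coset} in $G$ means a coset of a normal subgroup of finite index. Every coset is Zariski dense in $\SL$, and so contains loxodromic elements.

\begin{lemma}\label{galois}
Let $G,G'$ be admissible groups with the same set of translation lengths. Every coset in $G$ contains a smaller coset $\mathcal C$ with the following property. If $\gamma\in\mathcal C$ is loxodromic, $h\in G'$ and $\ell(h)=\ell(\gamma)$, then $\tr h=\pm\tr\gamma$ or $\tr h=\pm\overline{\tr\gamma}$.
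\end{lemma}

\begin{proof}
Let $\gamma_0N$ be the coset. Let $F$ be the finitely generated field obtained by adjoining to $\Q(\sqrt{-1})$ the entries of $G$ and $G'$ and their complex conjugates. Choose loxodromic $a,b\in N$ with no common fixed point, so that $\tau=\tr[a^{60},b^{60}]-2\ne0$.

Suppose first that $G$ preserves no circle. By (K5) some $c\in N$ has $\tr^2c$ non-real. Cassels' theorem \cite{Cas} embeds $F$ in $\Q_p$, for infinitely many $p$, so that a prescribed finite set of non-zero elements become units. Take $p\ge7$, and arrange that all entries and their conjugates are integral and that $\tau$, $\bar\tau$ and $\tr^2c-\overline{\tr^2c}$ are units. Reducing $(\gamma,\bar\gamma)$ modulo $p$ gives a homomorphism $G\to SL(2,\mathbf F_p)^2$.

By Dickson's classification, $\tr[x^{60},y^{60}]=2$ holds identically in every proper subgroup of $SL(2,\mathbf F_p)$. So $N$ maps onto each factor. Automorphisms of $PSL(2,\mathbf F_p)$ preserve $\tr^2$, so Goursat's lemma and the choice of $c$ show that $N$ maps onto the product. Hence there is a coset $\mathcal C\subset\gamma_0N$ on which $\tr^2\gamma-4$ is a non-residue and $\overline{\tr^2\gamma}-4$ is a non-zero residue.

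Write $\lambda=\lambda_\gamma$ and $\mu=\lambda_h$. The embedding of $F$ in $\Q_p$ extends to $F(\bar\lambda)$ but not to $F(\lambda)$. So some automorphism of the algebraic closure of $F$ fixes $F(\bar\lambda)$ and inverts $\lambda$. It fixes or inverts each of $\mu$ and $\bar\mu$. Dividing $\lambda\bar\lambda=\mu\bar\mu$ by its image gives $\lambda^2\in\{1,\mu^2,\bar\mu^2,|\mu|^4\}$. Since $|\lambda|=|\mu|>1$, the claim follows. Note that $\tr^2\gamma$ is not real, so $G'$ preserves no circle either.

If $G$ preserves a circle then, by the last remark with the groups exchanged, so does $G'$. Using only the first factor, choose $\mathcal C$ on which $\tr^2\gamma-4$ is a non-residue. Then $\lambda\notin F$. Both $\lambda^2$ and $\mu^2$ are real, so $\mu^2=\pm\lambda^2$. The minus sign would give $\tr h=\pm\sqrt{-1}(\lambda-\lambda^{-1})$ and hence $\lambda\in F$.
\end{proof}

\section{Proof of the Main Theorem}

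Most of the work lies in the following statement about traces.

\begin{theorem}\label{core}
Let $G_1,\dots,G_r$ be admissible groups, at least one of which has a transcendental trace. There is an index $i$ such that every coset in $G_i$ contains a loxodromic element $\gamma$ with the following property. If $h\in G_j$ and $\tr h=\tr\gamma$, then $h=A\gamma^{\pm1}A^{-1}$ for some $A\in\SL$ such that $AG_iA^{-1}$ is commensurable with $G_j$.
\end{theorem}

\noindent\textbf{Proof.} We divide the proof into seven steps.

\subsection*{Step 1: a curve of representations}
The entries of all the $G_j$ generate a finitely generated $\overline\Q$-algebra $\mathcal R\subset\C$. Its homomorphisms to $\C$ over $\overline\Q$ form an irreducible variety $V$. The inclusion is a smooth point of $V$, and a transcendental trace is a non-constant function on $V$. Almost every nearby point is an injective homomorphism, and so extends to an automorphism of the field $\C$. Such automorphisms do not affect the conclusion of the theorem. By (K3) and (K5) we may therefore assume that every $G_j$ with a transcendental trace preserves no circle.

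Choose an irreducible curve in $V$ through the inclusion on which some trace is non-constant, and let $\Sigma$ be its normalization. We obtain holomorphic families of representations $w\mapsto w(t)$, $t\in\Sigma$, which are the inclusions at a point $t_0$. An equality $\tr h=\tr\gamma$ holds in $\mathcal R$, and therefore \emph{holds for every $t$}.

Let $Z_j$ be the closure of the set of $t$ at which some element of infinite order in $G_j$ has trace in $(-2,2)$. A non-constant trace omits only finitely many values, so $\bigcup Z_j\neq\emptyset$. By (K3), $t_0\notin\bigcup Z_j$. Let $U$ be the component of $\Sigma\setminus\bigcup Z_j$ containing $t_0$. Fix $t_*\in\partial U$ and a local coordinate $t$ there. Call $j$ \emph{active} if $t_*\in Z_j$. Some index is active. An active group has a non-constant trace, and so preserves no circle.

Let $N\subset G_j$ be torsion-free of finite index, and let $w\in N\setminus\{I\}$. By the open mapping theorem $w(t)$ is loxodromic on $U$. Thus $\ell(w(t))$ is positive and harmonic there. Harnack's inequality gives $\ell(w(t))\ge c(t)\ell(w)$, with $c(t)>0$ independent of $w$. So the representation of $N$ is discrete and faithful on $U$. By J\o rgensen's theorem on algebraic limits \cite{Jor}, it is discrete and faithful at $t_*$.

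\subsection*{Step 2: the choice of the group}
Let $\delta$ be the largest dimension of the limit set of an active group. For active $j$ put
\[
\beta_j=\sup\Big\{x:\ \limsup_{k\to\infty}\frac1k\log\#\{w\in G_j[k]:\log\|w(t_*)\|\ge xk\}\ge\delta\Big\},
\]
with $\sup\emptyset=-\infty$. Choose an active $i$ with $\beta=\beta_i$ maximal, and write $G=G_i$. Its limit set has dimension $\delta$. Since $\log\|w(t_*)\|\le C(|w|+1)$, the number $\beta$ is finite. By discreteness at $t_*$, only $O(e^{4xk})$ elements of $G$ have $\log\|w(t_*)\|\le xk$. Hence $\beta\ge\delta/4>0$.

Suppose the theorem fails for a coset $\gamma_0N$ in $G$. We may take $N$ torsion-free. Then every loxodromic $\gamma\in\gamma_0N$ has a \emph{partner}: an element $h(\gamma)$ of some $G_j$ which has the same trace but does not satisfy the conclusion. We are free to conjugate it in $G_j$.

Fix $\alpha\in N$ which is loxodromic at $t_*$. Replace it by a power and conjugate the family $G(t)$ holomorphically near $t_*$, so that $\alpha(t)$ is diagonal with $|\alpha_{11}|>10$. This changes no trace, and changes norms by bounded factors. We claim that
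\begin{equation}\label{montel}
\begin{gathered}
g_{11}(t_*)\ne0\text{ for all }g\in N,\\
\text{and the zeros of the functions $g_{11}$, $g\in N$, accumulate at }t_*.
\end{gathered}
\end{equation}
Let $e_1,e_2\in\mathbf P^1$ be the fixed points of $\alpha$, so that $g_{11}=0$ means $ge_1=e_2$. If this happened at $t_*$, then $\alpha$ and $g\alpha g^{-1}$ would share one fixed point, and by discreteness both. Then $g$ would exchange $e_1$ and $e_2$ and have finite order, which is impossible.

The second assertion is a normal families argument of a familiar kind (compare \cite{Su2,DD}). If it fails, then $g(t)e_1\ne g'(t)e_2$ for all $g,g'\in N$ on a disc about $t_*$. Shrink the disc so that three of the functions $ge_1$ are everywhere distinct, and likewise three of the $g'e_2$. By Montel's theorem the family $\{ge_1\}$ is normal. For $b\in N$ the sequence $b^pge_1$ converges pointwise on the part of the disc in $U$, and hence on the whole disc. So $b(t)$ is never an irrational rotation there. But $i$ is active, so some element of $G$ has a non-constant trace which meets $(-2,2)$ in the disc. It is an irrational rotation at some point, and so is any power of it lying in $N\setminus\{I\}$. This proves (\ref{montel}).

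\subsection*{Step 3: blocks, letters and markers}
Let $\eps>0$ be small. We shall choose, in this order, numbers $\eta$ and $k$, a set of letters $\mathcal S\subset G[k_1]$, a disc $D$, markers $\mu_a$, and a large number $n$. The constants in $O(\eps)$ and $O(\eps n)$ are independent of $\eps$ and of all these choices. Constants in $O(1)$ and $\asymp$ may depend on the choices made before $n$. We use one constant $R$ in (K2) for all the groups.

For active $j$, call the elements of $G_j[k+R]$ \emph{blocks}. A block is \emph{heavy} if $\log\|w(t_*)\|\ge(\beta+\eps)(k+R)$. By the choice of $\beta$ there is $c=c(\eps)\in(0,1)$ such that, for large $k$, at most $e^{(\delta-c)k}$ blocks are heavy. Put $\eta=c\eps/8$. A sequence of $J$ blocks of $G_j$ is \emph{regular} if at most $\eps J$ of them are heavy. Fix $k\ge1/\eps$ so large that, for all $J$, the number of irregular sequences is at most
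\begin{equation}\label{irregular}
2^J(Ce^{\delta k})^Je^{-c\eps kJ}\le e^{(\delta-4\eta)kJ}.
\end{equation}

For $u\in\SL$ with $u_{11}\ne0$ put $x(u)=u_{21}/u_{11}$ and $y(u)=u_{12}/u_{11}$, so that
\begin{equation}\label{LDU}
u=\begin{pmatrix}1&0\\x(u)&1\end{pmatrix}\begin{pmatrix}u_{11}&0\\0&u_{11}^{-1}\end{pmatrix}\begin{pmatrix}1&y(u)\\0&1\end{pmatrix}.
\end{equation}
Direct computation gives
\begin{align}
(uv)_{11}&=u_{11}v_{11}\,(1+y(u)x(v)),\label{product}\\
x(uv)-x(uv')&=\frac{x(v)-x(v')}{u_{11}^2\,(1+y(u)x(v))\,(1+y(u)x(v'))},\label{contract}
\end{align}
and a transposed formula for $y$. Call $u$ \emph{good} if $|u_{11}|>10$ and $|x(u)|,|y(u)|<1/10$. By (\ref{contract}) with $v'=I$ and induction, every product of good matrices has $|x|,|y|\le1/4$.

We next extract a free semigroup, in the manner of Bishop--Jones \cite{BJ}. We claim that there are arbitrarily large $k_1$ and sets $\mathcal S\subset N\cap G[k_1]$, with $\#\mathcal S\ge e^{(\delta-\eta)k_1}$, whose elements are good at $t_*$ and satisfy there
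\begin{equation}\label{letters}
\begin{gathered}
\big|\log|w_{11}|-\beta k_1\big|<2\eps k_1,\\
|x(w)-x(w')|,\ |y(w)-y(w')|>|w_{11}|^{-2}+|w'_{11}|^{-2}\qquad(w\ne w').
\end{gathered}
\end{equation}
Indeed, along a sequence of $k'$ there are $e^{(\delta-o(1))k'}$ elements $w\in G[k']$ with $|\log\|w(t_*)\|-\beta k'|\le\eps k'$. Move them into $N$ using finitely many coset representatives. Since $N(t_*)$ spans the matrix algebra, one of finitely many pairs $g,g'\in N$ makes $|(gwg')_{11}|$ comparable to $\|w\|$. Then $\alpha^pgwg'\alpha^p$ is good for a fixed large $p$. These operations are boundedly many to one, and change $|w|$ and $\log\|w(t_*)\|$ by bounded amounts. Losing a factor $O(k')$, we may assume $T\le|w_{11}|\le2T$ for a single $T$. By (\ref{LDU}), $|x(w)-x(w')|\le2T^{-2}$ forces $w^{-1}w'$ into a fixed compact set. The same inequality for $y$ does so for $w'w^{-1}$. By discreteness each $w$ has boundedly many such neighbours, so a fixed proportion of the elements satisfies (\ref{letters}). This proves the claim. We take $k_1$ large compared with $(1+|\alpha|)/\eta$, and call the elements of $\mathcal S$ \emph{letters}.

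The same construction gives $\mu_0\in\gamma_0N$ which is good at $t_*$. Fix also $f\in N$ with $f_{11}f_{21}\ne0$ at $t_*$. Choose a closed disc $D$ about $t_*$ so small that:
\begin{itemize}
\item $D$ misses $Z_j$ for inactive $j$, and $f_{11}f_{21}\ne0$ on $D$;
\item $\alpha$, $\mu_0$ and all letters are good on $D$, and (\ref{letters}) holds on $D$;
\item $\log|w_{11}|$ varies by at most $1/100$ on $D$ for $w\in\mathcal S\cup\{\alpha\}$;
\item $\log\|w\|$ varies by at most $1$ on $D$ for every block $w$.
\end{itemize}

Finally we construct the markers. By (\ref{montel}) some $g_{11}$ vanishes at a point $t'$ as close to $t_*$ as we wish. We have
\[
(g\alpha^pf)_{11}=\alpha_{11}^p\,f_{11}\big(g_{11}+\alpha_{11}^{-2p}\,g_{12}\,x(f)\big),
\]
and $g_{12}\ne0$ wherever $g_{11}=0$. For large $p$ this function is non-zero on any prescribed finite subset of $D$, and has a zero exponentially close to $t'$. That zero is simple. Indeed, at a multiple zero the two terms in parentheses would have equal logarithmic derivatives, whereas the first is exponentially large in $p$ and the second is $O(p)$.

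Repeating this with $t'$ ever closer to $t_*$, we obtain $g_1,\dots,g_8\in N$ and interior points $t_1,\dots,t_8$ of $D$ such that $(g_a)_{11}$ has a simple zero at $t_a$ and does not vanish at $t_b$ for $b\ne a$. Take small disjoint closed discs $D_a\subset D$ about the $t_a$. Put $\mu_a=\alpha^pg_a\alpha^p$, with a new large $p$. This multiplies the diagonal entries of $g_a$ by $\alpha_{11}^{\pm2p}$ and leaves the others unchanged. Thus:
\begin{itemize}
\item $\mu_a$ is good on $D_b$ for $b\ne a$, and on a neighbourhood of $\partial D_a$;
\item $(\mu_a)_{11}$ has exactly one zero in $D_a$, counted with multiplicity;
\item $|(\mu_a)_{22}|<\min\{|(\mu_a)_{12}|,|(\mu_a)_{21}|\}$ on $D_a$.
\end{itemize}

\subsection*{Step 4: the zeros determine the word}
For large $m$ consider the words $\gamma=W_1W_2\in\gamma_0N$, where
\begin{align*}
W_1&=u_1\,\mu_0\,\mu_1\alpha^m\mu_2\alpha^m\mu_3\alpha^m\mu_4\,u_2,\\
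W_2&=u_3\,\mu_5\alpha^m\mu_6\alpha^m\mu_7\alpha^m\mu_8\,u_4,
\end{align*}
and $u_1,\dots,u_4$ are arbitrary words of $m$ letters. Let $n=Jk$ be the least multiple of $k$ exceeding $4mk_1+6m|\alpha|+2\sum_{a=0}^8|\mu_a|+R$. Then $|W_1|,|W_2|\le n/2$ and $|\gamma|+R\le n$. Also $4mk_1=n-O(\eps n)$ and $m=O(\eps n)$, and there are at least $e^{(\delta-2\eta)n}$ words. For $\nu\le m$ let $\omega_\nu(\gamma)$ consist of the last $\nu$ letters of $u_1$ and the first $\nu$ letters of $u_2$.

\begin{lemma}\label{decode}
The function $\tr\gamma(t)$ has exactly one zero $z_a(\gamma)$ in $D_a$, and
\begin{equation}\label{size}
|\tr\gamma(t)|=|t-z_a(\gamma)|\,e^{\beta n+O(\eps n)}\qquad(t\in D_a).
\end{equation}
If $\omega_\nu(\gamma)\ne\omega_\nu(\gamma')$ and $1\le a<b\le4$, then
\[
\max_{c\in\{a,b\}}|z_c(\gamma)-z_c(\gamma')|\ge e^{-2\beta\nu k_1-O(\eps n)}.
\]
The same holds for $u_3,u_4$ and $5\le a<b\le8$.
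\end{lemma}

\begin{proof}
Rotate $\gamma$ to the form $\mu w$, where $\mu=\mu_a$. On $D_a$ the word $w$ is a product of good matrices. By (\ref{product}) and (\ref{letters}), $|w_{11}|=e^{\beta n+O(\eps n)}$. With $x=x(w)$ and $y=y(w)$ we have $\tr\gamma=w_{11}\Phi_\gamma$, where
\[
\Phi_\gamma=\mu_{11}+\mu_{12}x+\mu_{21}y+\mu_{22}(xy+w_{11}^{-2}).
\]
Near $\partial D_a$, $|\Phi_\gamma-\mu_{11}|<|\mu_{11}|/2$. By Rouch\'e's theorem $\Phi_\gamma$ has exactly one zero, and it stays away from $\partial D_a$. The maximum principle, applied to $\Phi_\gamma/(t-z_a)$ and to its reciprocal, gives $|\Phi_\gamma|\asymp|t-z_a|$. This proves (\ref{size}).

For $c\in\{a,b\}$ rotate $\gamma,\gamma'$ to $\mu_cw,\mu_cw'$, and evaluate everything at $z_c(\gamma)$. Let $u^+$ and $u^-$ be the longest common prefix and suffix of the words $w,w'$. By (\ref{contract}) and (\ref{letters}),
\[
|x-x'|\asymp|u^+_{11}|^{-2},\qquad|y-y'|\asymp|u^-_{11}|^{-2}.
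\]
One of $u^\pm$ contains fewer than $\nu$ letters. So the larger of these two quantities is at least $e^{-2\beta\nu k_1-O(\eps n)}$.

We must exclude cancellation between them. Put $\Delta_c=\log|u^+_{11}/u^-_{11}|$. Passing from $a$ to $b$ moves at least one factor $\alpha^m$ from $u^+$ to $u^-$, which lowers $\Delta$ by at least $2m\log10-O(1)$. By (\ref{product}), the change of evaluation point alters it by at most $10m/100+4m\log(17/15)+O(1)<m$. Hence $|\Delta_c|\ge m$ for some $c\in\{a,b\}$. For this $c$, with $\mu=\mu_c$, the equation $\Phi_\gamma(z_c(\gamma))=0$ gives
\[
\Phi_{\gamma'}(z_c(\gamma))=(\mu_{12}+\mu_{22}y)(x'-x)+(\mu_{21}+\mu_{22}x')(y'-y)+O\big(e^{-2\beta n+O(\eps n)}\big).
\]
Both coefficients have modulus $\asymp1$, so one of the first two terms dominates the other. It also dominates the error, since $\nu k_1\le n/4$. The left side has modulus $\asymp|z_c(\gamma)-z_c(\gamma')|$.
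\end{proof}

In particular our words are loxodromic, and distinct words have distinct traces.

\subsection*{Step 5: the zeros are localized in the partner}
The trace of $h(\gamma)$ is non-constant and vanishes in $D$, so $h(\gamma)$ belongs to an active group. By (K2) we may conjugate it to a product of blocks $h_1\cdots h_J$. Distinct words have distinct partners. By (\ref{irregular}), the sequence of blocks is therefore regular for at least half of the words, and we discard the others.

Place the blocks around a circle of length $n$, each occupying length $k$. For an arc $I$ made of blocks, let $h_I$ be their product in order. Regularity gives
\begin{equation}\label{upper}
\log\|h_I(t)\|\le\beta|I|+O(\eps n)\qquad(t\in D).
\end{equation}
For a point $q$ between two blocks, let $I(q,\rho)$ be the arc with centre $q$ and radius $\rho$, rounded to whole blocks.

\begin{lemma}\label{local}
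For each $\gamma$ and $a$ there is a point $q_a(\gamma)$ with the following property. Let $\rho\le n/4$, and suppose that $h(\gamma')$ has the same blocks as $h(\gamma)$ on $I(q_a(\gamma),\rho)$. Then $|z_a(\gamma)-z_a(\gamma')|\le e^{-2\beta\rho+O(\eps n)}$.
\end{lemma}

\begin{proof}
Put $z=z_a(\gamma)$, and let $h^{(j)}=h_j\cdots h_Jh_1\cdots h_{j-1}$. Then
\[
\frac{d}{dt}\tr h=\sum_j\tr\Big(\frac{dh_j}{dt}\,h_j^{-1}\,h^{(j)}\Big).
\]
By (\ref{size}) the left side has modulus $e^{\beta n+O(\eps n)}$ at $z$. So some $M=h^{(j)}(z)$ has $d(o,Mo)\ge2\beta n-O(\eps n)$. Let $q_a(\gamma)$ be the corresponding cut.

Let $P$ and $S$ be the initial and final parts of this product of length $\rho$, evaluated at $z$. By (\ref{upper}),
\[
d(o,Po)\le2\beta\rho+O(\eps n),\qquad d(Po,Mo)\le2\beta(n-\rho)+O(\eps n).
\]
Since triangles are thin, $Po$ is within $O(\eps n)$ of the point of $[o,Mo]$ at distance $2\beta\rho$ from $o$. In the same way $S^{-1}o$ is within $O(\eps n)$ of the corresponding point of $[o,M^{-1}o]$. But $\tr M=0$, so $M^{-1}=-M$ and these two segments coincide. Hence $\|SP\|\le e^{O(\eps n)}$.

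Now $SP=h_I(z)$ for $I=I(q_a(\gamma),\rho)$, and this is also a factor of a cyclic rotation of $h(\gamma')$ at $z$. Applying (\ref{upper}) to the complementary arc gives $|\tr\gamma'(z)|\le e^{\beta(n-2\rho)+O(\eps n)}$. Compare this with (\ref{size}) for $\gamma'$.
\end{proof}

\subsection*{Step 6: cutting the partner in two}
Losing a factor at most $rJ^8$, we may assume that all partners lie in one active group $G'$ and that $q_1,\dots,q_8$ do not depend on $\gamma$. Choose $\gamma$ uniformly from the remaining words. Write $\En$ for Shannon entropy, and $\hh_I$ for the sequence of blocks on a union of arcs $I$. Counting blocks gives $\En(\hh_I)\le\delta|I|+O(\eps n)$. The whole sequence determines $\gamma$, and so has entropy at least $\delta n-O(\eps n)$. It follows that $\hh_I$ and $\hh_{I'}$ have mutual information $O(\eps n)$ whenever $I$ and $I'$ are disjoint.

Put $\rho=\nu k_1$ and $I_a=I(q_a,\rho)$. We have kept at least the fraction $1/(2rJ^8)$ of all words, so
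\begin{equation}\label{ent1}
\En(\omega_\nu)\ge2\delta\rho-O(\eps n).
\end{equation}
Let $1\le a<b\le4$. By Lemma \ref{local}, the blocks on $I_a\cup I_b$ confine $(z_a,z_b)$ to a ball in $\C^2$ of radius $e^{-2\beta\rho+O(\eps n)}$. By Lemma \ref{decode}, such a ball has room for only $e^{O(\eps n)}$ values of $\omega_\nu$. Thus
\begin{equation}\label{ent2}
\En(\omega_\nu\mid\hh_{I_a\cup I_b})=O(\eps n).
\end{equation}

For any finite random variables, $\En(\omega)$ is at most $\En(\omega\mid X)+\En(\omega\mid Y)$ plus the mutual information of $X$ and $Y$. If $I_1\cup I_2$ is disjoint from $I_3\cup I_4$, then (\ref{ent1}) and (\ref{ent2}) therefore force $\rho=O(\eps n)$. Taking $\rho$ to be a sufficiently large fixed multiple of $\eps n$, we find $a\in\{1,2\}$ and $b\in\{3,4\}$ with $q_a,q_b$ at distance $O(\eps n)$.

Apply (\ref{ent2}) to this pair with $\nu=m$. We obtain an arc $I$ of length $n/2+O(\eps n)$ with $\En(W_1\mid\hh_I)=O(\eps n)$. There is a similar arc $I'$ for $W_2$. Then $\En(\hh_{I\cup I'})\ge\delta n-O(\eps n)$, which gives $|I\cap I'|=O(\eps n)$. So we may replace $I'$ by the complement of $I$.

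Put $v_1=h_I$ and $v_2=h_{I'}$. Then $h(\gamma)$ is conjugate in $G'$ to $v_1v_2$. Using (\ref{ent1}) with $\nu=m$,
\[
\En(v_1\mid W_1)\le\En(\hh_I)+\En(W_1\mid\hh_I)-\En(W_1)=O(\eps n),
\]
and likewise $\En(v_2\mid W_2)=O(\eps n)$. For $j=1,2$ and each value $W$ of $W_j$, choose $\phi_j(W)\in G'$ independently according to the law of $v_j$ given $W_j=W$. By Jensen's inequality, the expected proportion of words with $v_1=\phi_1(W_1)$ and $v_2=\phi_2(W_2)$ is at least $\exp(-\En(v_1\mid W_1)-\En(v_2\mid W_2))$. Hence there are functions $\phi_1,\phi_2$ and at least $e^{\delta n-O(\eps n)}$ pairs $(W_1,W_2)\in G[n/2]^2$ for which $\phi_1(W_1)\phi_2(W_2)$ is a partner of $W_1W_2$. In particular
\begin{equation}\label{bilinear}
\tr(W_1W_2)=\tr\big(\phi_1(W_1)\phi_2(W_2)\big).
\end{equation}

\subsection*{Step 7: linear algebra}
We now return to the matrices at $t_0$. Regard the pairs just found as the edges of a bipartite graph, with $O(e^{\delta n/2})$ vertices on each side. Call a set of vertices \emph{large} if it has at least $e^{\delta n/2-O(\eps n)}$ elements. Repeatedly deleting vertices of small degree, we reach a non-empty graph in which every vertex has a large set of neighbours. If $\eps$ is small, Lemma \ref{variety} shows that a proper subset of $\SL$ defined by one equation of degree at most two contains only an exponentially small proportion of any large set.

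In particular, most quadruples of neighbours of any $W_1$ are bases of the matrix algebra. By averaging, there is one basis $X_1,\dots,X_4$ with a large set $\mathcal X$ of common neighbours. For $W\in\mathcal X$, the four equations $\tr(WX_j)=\tr(\phi_1(W)\phi_2(X_j))$ express $W$ as a fixed linear function of $\phi_1(W)$. Since $\mathcal X$ spans, this linear map is invertible. So $\phi_1$ agrees on $\mathcal X$ with a linear map $\Psi$. We have $\det\Psi(W)=1$ on $\mathcal X$, and hence on all of $\SL$. Thus $\Psi$ is an isometry of the quadratic form $\det$. By the usual description of $O(4,\C)$, there are $A,B\in\SL$ and a sign such that
\[
\phi_1(W)=AW^{\pm1}B\qquad(W\in\mathcal X).
\]
These matrices lie in $G'$. For small $\eps$, Proposition \ref{gap} shows that $A$ carries the limit set of $G$ onto that of $G'$. By (K4), $AGA^{-1}$ and $G'$ are commensurable.

Averaging again, some $W_2$ has a large, and hence spanning, set of neighbours $W$ in $\mathcal X$. Since $\tr(WW_2)=\tr(W^{-1}W_2^{-1})$, equation (\ref{bilinear}) gives $\phi_2(W_2)=B^{-1}W_2^{\pm1}A^{-1}$. So $AW^{\pm1}W_2^{\pm1}A^{-1}$ is a partner of $\gamma=WW_2$. But $W^{\pm1}W_2^{\pm1}$ is conjugate in $G$ to $\gamma^{\pm1}$, so this element satisfies the conclusion of the theorem. This contradicts the definition of a partner, and proves Theorem \ref{core}. \hfill$\square$

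\bigskip
\noindent\textbf{Proof of the Main Theorem.}
Suppose first that the length sets agree. Let $G_1,G_2$ be the preimages of $\Gamma_1,\Gamma_2$. Apply Theorem \ref{core} to these two groups and their complex conjugates $\overline G_1,\overline G_2$. By symmetry we may suppose that it selects $G_1$. Take the element $\gamma$ in a coset $\mathcal C$ given by Lemma \ref{galois}. Some $h\in G_2$ has the same length, so one of $\pm h,\pm\bar h$ has the same trace. Hence a conjugate of $G_1$ is commensurable with $G_2$ or with $\overline G_2$. Complex conjugation is induced by a reflection of $\Hy$, so the last assertion of the Main Theorem follows.

Conjugate so that $\Gamma_1$ and $\Gamma_2$ are commensurable, and let $\Lambda$ be their commensurator in $\Isom(\Hy)$. By (K4) it is discrete and contains both with finite index. Let $\Lambda^+$ be its orientation-preserving subgroup, with preimage $G$. Let $N\subset\Gamma_1\cap\Gamma_2$ be normal of finite index in $\Lambda$. Apply Lemma \ref{galois} with $G'=G$, and Theorem \ref{core} to $G,\overline G$. Whichever group is selected, we conclude:
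\begin{enumerate}
\item[$(*)$] Every coset of $N$ in $\Lambda^+$ contains a loxodromic $\gamma$ such that each element of $\Lambda^+$ of length $\ell(\gamma)$ is conjugate in $\Lambda$ to $\gamma^{\pm1}$.
\end{enumerate}

Let $\pi_j(g)$ be the number of fixed points of $g\in\Lambda$ in $\Lambda/\Gamma_j$. It depends only on $gN$, satisfies $\pi_j(g)=\pi_j(g^{-1})$, and vanishes off $\Lambda^+$. Let $\gamma\in\Lambda^+$ be loxodromic, with centralizer $Z$ in $\Lambda$. The conjugacy classes of $\Gamma_j$ inside the $\Lambda$-class of $\gamma$ correspond to the $Z$-orbits of fixed points $x\Gamma_j$. Such an orbit has size $[Z:Z\cap x\Gamma_jx^{-1}]$. Since $Z$ acts on the axis of $\gamma$ by translations, with finite kernel, this size is proportional to the primitive length of $x^{-1}\gamma x$ in $\Gamma_j$. Therefore
\begin{equation}\label{induction}
\sum_{[h]_{\Gamma_j}\subset[\gamma]_\Lambda}\ell_0(h)=c_\gamma\,\pi_j(\gamma),
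\end{equation}
where $c_\gamma>0$ does not depend on $j$.

Clearly (a) implies (b), and (b) implies $\Theta_{\Gamma_1}=\Theta_{\Gamma_2}$ by Theorem \ref{poisson}. Assume this last equality. The length sets then agree, so the preceding discussion applies. For $\gamma$ as in $(*)$, formula (\ref{induction}) shows that $\Theta_{\Gamma_j}(\ell(\gamma))$ is $\pi_j(\gamma)$ times a positive number independent of $j$. So $\pi_1=\pi_2$ on every coset of $N$, which is (d). Condition (c) implies (d) in the same way, with the factor $|1-\lambda_\gamma^{-2}|^{-2}$ omitted from $\Theta$. Conversely, (d) implies (c) by (\ref{induction}) and induction on the length. Finally, (d) implies (a) by transplantation \cite{Ber,BGP}. \hfill$\square$

\bigskip
We next deduce that the poles usually determine the manifold outright.

\begin{corollary}\label{generic}
Let $\Gamma$ be non-elementary with a transcendental trace. Suppose that $\Omega(\Gamma)/\Gamma$, with its Poincar\'e metric, is not a cover of degree at least three of a hyperbolic $2$-orbifold. Then every $M(\Gamma')$ with the same scattering poles is isometric to $M(\Gamma)$. In the quasi-conformal deformation space of any non-elementary $\Gamma$, these hypotheses hold outside a meagre set of measure zero.
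\end{corollary}

\begin{proof}
The series $\sum_l\Theta_\Gamma(l)e^{-sl}$ has abscissa of convergence $\delta>0$, so $\Gamma'$ is non-elementary. By the Main Theorem, $\Gamma,\Gamma'$ are a Sunada pair in some $\Lambda$. The cover $\Omega(\Gamma)/\Gamma\to\Omega(\Gamma)/\Lambda$ has degree $[\Lambda:\Gamma]$, which is therefore at most two. So $\Gamma$ is normal in $\Lambda$. Equality of the permutation characters gives $\Gamma'\subset\Gamma$ and equal indices, and hence $\Gamma'=\Gamma$.

The deformation space is covered by the Teichm\"uller space of $\Omega(\Gamma)/\Gamma$. Let $X\to O$ be a cover of degree at least three, where $X$ is a union of boundary components and $O$ is connected. Let $O$ have underlying surface $|O|$, with $p$ cone points and $q$ corner reflectors. Its Teichm\"uller space has real dimension $-3\chi(|O|)+2p+q$ \cite[Chapter 13]{Thu}. This is at most
\[
4|\chi(O)|+2\le\tfrac43|\chi(X)|+2<3|\chi(X)|,
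\]
and the last number is the dimension of the Teichm\"uller space of $X$. There are countably many marked topological types of covers, and countably many marked groups with algebraic traces. The hypotheses thus fail only on countably many smooth images of manifolds of lower dimension.
\end{proof}

\begin{corollary}\label{isolated}
In a product of two deformation spaces of non-elementary groups, a pair with the same scattering poles is either a Sunada pair or is isolated among the pairs with the same scattering poles.
\end{corollary}

\begin{proof}
The pairs with $\Theta_{\Gamma_1}=\Theta_{\Gamma_2}$ are those for which the series $\sum_l\Theta_{\Gamma_j}(l)e^{-sl}$ agree for all $s\ge3$. By Harnack's inequality for the functions $\log|\lambda_\gamma|$, these series converge normally on a common complex neighbourhood of any given pair. So these pairs form a real-analytic set, and a non-isolated point of it lies on a non-constant analytic arc in the set. All but countably many points of the arc have a transcendental trace. By the proof of the Main Theorem they are Sunada pairs.

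Uncountably many of them have the same abstract data: the finitely presented group $\Lambda$, its orientation character, the embeddings of the two marked groups, the subgroup $N$, and the orientation of the conjugating isometry. At these points the two representations of $N$, and their twists by elements of $\Lambda$, have the same squared traces, up to prescribed complex conjugations. By analyticity this holds along the whole arc. Non-elementary representations with equal squared traces are conjugate by a unique M\"obius map. So at every point of the arc the first representation of $N$ extends uniquely to $\Lambda$, with the given orientation character. The extension restricts to $\Gamma_1$ and to a conjugate of $\Gamma_2$. Its image is discrete, and equality of permutation characters passes to quotient groups. Hence every point of the arc is a Sunada pair.
\end{proof}

\noindent\textbf{Remarks:}
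\begin{enumerate}
\item Statement $(*)$ also classifies the pairs with equal length sets. Under the hypothesis of the Main Theorem, the length sets agree exactly when the groups can be placed with finite index in a discrete group $\Lambda$ so that they meet the same conjugacy classes of $\Lambda$. This is a converse to the construction of Leininger--McReynolds--Neumann--Reid \cite{LMNR}.

\item Some hypothesis like ours is needed. Vign\'eras \cite{Vig} found isospectral arithmetic surfaces which do not come from Sunada's construction \cite{Che}. By separation of variables, the corresponding Fuchsian $3$-manifolds have the same scattering poles. Our method says nothing about isolated pairs with algebraic traces, because it has no parameter to vary. For these the following question remains open: \emph{must two convex co-compact hyperbolic $3$-manifolds with the same scattering poles be commensurable?}
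\end{enumerate}

\end{document}
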